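\documentclass[12pt]{article}
\usepackage{amsmath,amssymb,amsthm,a4}
\newcommand{\C}{\mathbb C}
\newcommand{\R}{\mathbb R}
\newcommand{\Q}{\mathbb Q}
\newcommand{\Z}{\mathbb Z}
\newcommand{\h}{\mathfrak h}
\newcommand{\vac}{\mathbf 1}
\newcommand{\W}{\mathcal W_Q}
\newcommand{\LL}{\mathcal L}
\newcommand{\A}{\mathcal A}
\newcommand{\N}{\mathcal N}
\newcommand{\supp}{\operatorname{supp}}
\newcommand{\pf}{\noindent{\bf Proof: }}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{lem}[theorem]{Lemma}
\newtheorem{cor}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}

\begin{document}
\begin{center}
{\Large\bf Classification of unitary rational vertex operator algebras
containing a Casimir algebra}
\end{center}
\begin{center}
Claude\\
Autonomous unpublished manuscript
\end{center}

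\begin{abstract}
Let $Q$ be a root lattice of rank $\ell$ and $\W$ its Casimir $W$-algebra, of
central charge $\ell$. Every unitary strongly rational conformal extension of
$\W$ is shown to be an orbifold of a lattice vertex operator algebra by a
finite group whose order is bounded in terms of $\ell$. The case $\ell=1$ is
the unitary classification at $c=1$. The unitary rational $N=1$ vertex operator
superalgebras with $c=3/2$ are classified as a consequence.

2020MSC: 17B69, 81T40
\end{abstract}

\section{Introduction}

We extend the classification of unitary rational vertex operator algebras with
$c=1$ to arbitrary rank. Let $Q$ be a direct sum of root lattices of types
$A,D,E$, of total rank $\ell$, and let $G$ be the corresponding compact adjoint
group. The Casimir algebra $\W=V_Q^G$ is the principal $W$-algebra of central
charge $\ell$. For $Q=A_1$ it is $L(1,0)$, which lies in every unitary vertex
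operator algebra with $c=1$. We prove that every unitary strongly rational
vertex operator algebra $V$ having $\W$ as a unitary conformal subalgebra is a
lattice orbifold:
\begin{equation}\label{main}
V\cong\Big(\bigoplus_{g\in N}M(g)\Big)^{\Gamma}.
\end{equation}
Here $\Gamma$ is a finite group of automorphisms of a lattice vertex operator
algebra $V_L$, $N$ is a normal subgroup of $\Gamma$, and $M(g)$ is an
irreducible $g$-twisted $V_L$-module, equal to $V_L$ when $g=1$. The order of
$\Gamma$ can be bounded in terms of $\ell$. Theorem \ref{classification}
describes the pairs $(L,\Gamma)$ and gives the converse.

The list at $c=1$ is due to Ginsparg \cite{G}. It consists of $V_L$, $V_L^+$ and
the fixed point subalgebras of $V_{A_1}$ under $A_4,S_4,A_5$. Kiritsis \cite{K}
derived its characters from the Serre--Stark theorem on modular forms of weight
$1/2$. Dong and Mason \cite{DM} characterized $V_L$, and Dong and Jiang
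\cite{DJ} proved the rationality of the tetrahedral orbifold. Carpi \cite{C}
and F.~Xu \cite{X} classified conformal nets with $c=1$ under spectral
hypotheses. The rationality of the icosahedral orbifold \cite{Xu1} and of all
finite orbifolds \cite{R} is now known, and the classification at $c=1$ has
been completed; see \cite{GR}, \cite{CGG}, \cite{Xu2}. We know of no such
classification for $\ell\geq2$, even for the $W_3$-algebra at $c=2$ or for
$L(1,0)\otimes L(1,0)$. The class treated here includes all unitary framed
vertex operator algebras of integral central charge, and so the moonshine
module. The case $Q=A_1\oplus A_1$ yields the chiral form of the list of Dixon,
Ginsparg and Harvey \cite{DGH} at $c=3/2$ (Corollary \ref{super}).

The degenerate $\W$-modules in $V$ form a subalgebra $V_Q^H$ for a closed
subgroup $H$ of $G$, by a theorem of Carpi. The main point is that the identity
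component $H^0$ is a torus. For $\ell\geq2$ the Serre--Stark theorem is not
available. Instead we encode the irreducible $V$-modules by signed measures on
$\R^\ell$ with integer masses, whose span is stable under the Fourier transform.
The action of $SL_2(\Z)$ forces periodicity along certain roots. Using this we
remove the negative masses without losing integrality, and apply Cohen's
idempotent theorem. The outcome is that the Weyl density of $H^0$ is constant.
The use of Cohen's theorem to recognize Dirac combs is an idea of Meyer
\cite{Me}; see also \cite{Cor}, \cite{Ko}. The lattice $L$ is then obtained
from a subnet of finite index.

Unitarity is essential to our proof, and we do not treat nonunitary extensions.
The hypothesis $\W\subset V$ cannot be dropped in general: the tensor product of
the level one algebras of types $G_2$ and $F_4$ has $c=8$ and irrational global
dimension, so it is not a lattice orbifold. Two of the quoted results, Theorems
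\ref{nets}(1) and \ref{orb}(1), come from recent preprints.

Section 2 collects the results we quote. In Section 3 we determine the unitary
$\W$-modules and construct the measures. Section 4 shows that $H^0$ is a torus,
and Section 5 contains the classification.

\section{Preliminaries}

A vertex operator algebra is \emph{strongly rational} if it is simple,
self-dual, of CFT type, rational and $C_2$-cofinite. Unitary vertex operator
algebras are assumed simple. Subalgebras and extensions have the same Virasoro
element unless stated otherwise.

Set $\h=\R\otimes Q$. Let $\Sigma$ be the root system, $W$ the Weyl group and
$Q^\circ$ the dual lattice. Let $M(1)$ be the Heisenberg vertex operator algebra
of $\h_\C$ and $M(1,\lambda)$, $\lambda\in\h_\C$, its Fock modules. For an even
lattice $L\subset\h$ of any rank we write $V_L=M(1)\otimes\C[L]$.

The maximal torus of $G$ is $T=\h/Q^\circ$, with characters
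$x^\beta(\xi)=e^{2\pi i(\beta,\xi)}$, $\beta\in Q$. An element
$f=\sum f_\beta x^\beta$ of the group algebra is regarded as a function on
$\h$, on $T$ or on $T_\C$. If $S\subset T$ is a closed subgroup, then
$V_Q^S=V_{Q_S}$, where $Q_S=\{\beta\in Q\mid x^\beta|_S=1\}$. In particular
$\W\subset M(1)^W$.

The \emph{symbol} of $v\in M(1)_k$ is the polynomial of degree $k$ on $\h$
obtained by setting $a(-n)=0$ for $a\in\h$, $n\geq2$. The next result is from
\cite{FKRW}, \cite{A}.

\begin{theorem}\label{casimir}
$\W$ is strongly generated by vectors $w_1,\dots,w_\ell$ whose symbols
$P_1,\dots,P_\ell$ generate $\C[\h]^W$. The action on the vectors
$e^\lambda\in M(1,\lambda)$ identifies its Zhu algebra with $\C[\h]^W$. Thus its
irreducible modules are the irreducible quotients $\LL(\lambda)$ of
$\W\cdot e^\lambda$, for $\lambda\in\h_\C/W$.
\end{theorem}

Put $Z_M(v,\tau)={\rm tr}_M\,o(v)q^{L(0)-c/24}$, where $q=e^{2\pi i\tau}$. If
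$V$ is strongly rational with irreducible modules $M^0=V,\dots,M^d$, then by
\cite{Z} there is an invertible matrix $(s_{ij})$ such that
\begin{equation}\label{zhu}
Z_{M^i}(v,-1/\tau)=\tau^k\sum_js_{ij}Z_{M^j}(v,\tau),\qquad v\in V_{[k]}.
\end{equation}
If $M^1,\dots,M^d$ have positive weights, then all $s_{0j}>0$ \cite{DJX}. This
is the case when the $M^j$ are unitary.

We use conformal nets as in \cite{CKLW}. An inclusion of nets always has the
same Virasoro subnet, and is therefore an irreducible inclusion of local
algebras \cite{C}.

\begin{theorem}\label{nets}
(1) {\rm\cite{O}} A unitary strongly rational vertex operator algebra $V$ is
strongly local, its net $\A_V$ is completely rational, and its irreducible
modules are unitary.

(2) {\rm\cite{CKLW}} For strongly local $V$, unitary subalgebras correspond
bijectively to covariant subnets of $\A_V$. For a compact group $K$ of unitary
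automorphisms, $\A_{V^K}=\A_V^K$, and the unitary subalgebras containing $V^K$
are the $V^H$ with $H\subset K$ closed. Isomorphisms of such nets come from
unitary isomorphisms of the vertex operator algebras.

(3) {\rm\cite{Lo}} Complete rationality passes to subnets and to extensions of
finite index.
\end{theorem}

If $U\subset V$ is a unitary subalgebra and $M\subset V$ is a $U$-submodule,
then $\A_U$ acts on the completion of $M$ through the closed smeared vertex
operators of $M$. So the module and the representation determine each other.

\begin{theorem}\label{orb}
Let $U$ be strongly rational and $\Gamma$ a finite group of automorphisms.

(1) {\rm\cite{R}} $U^\Gamma$ is strongly rational.

(2) {\rm\cite{Mc}} Induction is a braided equivalence from $U^\Gamma$-modules to
$\Gamma$-equivariant objects in the $\Gamma$-crossed category of twisted
$U$-modules. Its inverse takes $\Gamma$-invariants.
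\end{theorem}

\begin{theorem}[Cohen \cite{Co}]\label{cohen}
If the Fourier transform of a finite measure on a compact abelian group is
integer-valued, then it is a finite integral combination of characteristic
functions of cosets of subgroups of the dual group.
\end{theorem}

\section{The vertex operator subalgebra $\W$}

\begin{lem}\label{real}
If $\LL(\lambda)$ is unitary, then $\lambda\in\h$.
\end{lem}

\pf For a polynomial map $p$ on $\h_\C$, let $\bar p$ have the conjugate
coefficients. A product of modes of $\W$ of total degree zero acts on $e^\xi$ by
a polynomial in $\xi$. This polynomial is determined by its values at real
$\xi$, where $M(1,\xi)$ is unitary. So if $o(v)$ acts by $p\in\C[\h]^W$, its
formal adjoint acts by $\bar p$. Unitarity of $\LL(\lambda)$ gives
$\bar p(\lambda)=\overline{p(\lambda)}$ for all invariants $p$. Hence
$\bar\lambda=w\lambda$ for some $w\in W$. Write $\lambda=a+ib$ with $a,b\in\h$,
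so that $wb=-b$.

The mode of $w_j$ raising weights by one sends $e^\xi$ to $p_j(\xi)(-1)e^\xi$,
where $p_j:\h_\C\to\h_\C$ is a $W$-equivariant polynomial map with leading term
$\nabla P_j$. The gradients $\nabla P_j$ generate the $\C[\h]^W$-module of
equivariant polynomial maps, and hence so do the $p_j$. For any equivariant $p$
there is therefore a combination $D$ of products of modes with
$De^\xi=p(\xi)(-1)e^\xi$. As above, $D^\dagger D$ acts on $e^\xi$ by
$(\bar p(\xi),p(\xi))$.

The stabilizer of $\lambda$ fixes $b$. By interpolation on $W\lambda$ and
averaging we can choose $p$ with $p(\lambda)=b$. Then
$\bar p(\lambda)=\overline{p(w\lambda)}=-b$. Positivity of $D^\dagger D$ gives
$-(b,b)\geq0$, so $b=0$. \qed

\medskip
For $\lambda\in\h$ put $\Phi_\lambda=\{\alpha\in\Sigma\mid(\alpha,\lambda)\in\Z\}$.
Let $Q_\lambda$ and $W_\lambda$ be its root lattice and Weyl group. These depend
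only on $\lambda+Q^\circ$. Choose positive roots $\Phi_\lambda^+$ for which
$\lambda$ is dominant, and let $\rho_\lambda$ be their half sum. We abbreviate
$Z_{M(1,\xi)}$ to $Z_\xi$. For type $A$, character formulas of the following
kind appear in \cite{FKRW}.

\begin{lem}\label{trace}
For $\lambda\in\h$ and $v\in\W$,
\begin{equation}\label{weyl}
Z_{\LL(\lambda)}(v,\tau)=\sum_{w\in W_\lambda}\det(w)\,
Z_{\lambda+\rho_\lambda-w\rho_\lambda}(v,\tau).
\end{equation}
\end{lem}

\pf Let $\tilde G$ be the universal cover of $G$ and
$g=\exp(2\pi i\lambda)\in\tilde G$. The centralizer $C$ of $g$ is connected, with
root system $\Phi_\lambda$, and $\W\subset V_Q^C=V_{Q_\lambda}^C$. The Lie algebra
of $C$ acts by zero modes on the irreducible $V_{Q_\lambda}$-module
$M(1)\otimes\C[\lambda+Q_\lambda]$. Let $M_\lambda\subset M(1,\lambda)$ be the
space of its highest weight vectors of weight $\lambda$. This space contains
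$e^\lambda$ and is an irreducible $V_Q^C$-module by Schur--Weyl duality
\cite{DLM}, \cite{KR}. By Weyl's character formula, its trace function is the
right side of (\ref{weyl}).

It remains to see that $M_\lambda$ is irreducible over $\W$. Since $M(1,\lambda)$
is unitary, it suffices to show that any $\W$-endomorphism $\pi$ of
$M(1,\lambda)$ commutes with $V_Q^C$.

Every irreducible $\tilde G$-module $R$ occurs in a homogeneous subspace of some
$V_{Q+\gamma}$, $\gamma\in Q^\circ$, and $R^*$ occurs in the contragredient
module. Let $Y$ denote the vertex operators of $V_Q$ and the standard
intertwining operators $V_{Q+\gamma}\times V_Q\to V_{Q+\gamma}$ and
$V_{Q-\gamma}\times V_{Q+\gamma}\to V_Q$. All are $\tilde G$-equivariant.
Following \cite{Li}, put
$$Y_\lambda(u,z)=Y\Big(z^{\lambda(0)}\exp\Big(\sum_{k\geq1}
\frac{\lambda(k)}{-k}(-z)^{-k}\Big)u,z\Big).$$
Then $(M(1),Y_\lambda)$ is $M(1,\lambda)$. For
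$t=\sum t^1\otimes t^2\otimes t^3\in V_Q\otimes R^*\otimes R$ of $\h$-weight zero,
the matrix coefficients on $M(1)$ of
\begin{gather}
\sum Y_\lambda(t^1,z_1)Y_\lambda(t^2,z_2)Y_\lambda(t^3,z_3),\label{prod}\\
\sum Y_\lambda\big(Y(t^1,z_1-z_3)Y(t^2,z_2-z_3)t^3,z_3\big)\label{iter}
\end{gather}
are analytic continuations of each other \cite{DL}, \cite{Li}.

Let $t$ be $\tilde G$-invariant. Then (\ref{iter}) involves only vertex operators
of $\W$, so $\pi$ commutes with (\ref{prod}). Taking $z_3$ once around $0$ in
(\ref{prod}) replaces $t$ by $(1\otimes1\otimes g)t$. Thus $\pi$ commutes with
(\ref{iter}) for this tensor also. The leading coefficient of $Y(t^2,z)t^3$ is
$\langle t^2,t^3\rangle\vac$. It follows that $\pi$ commutes with
$Y_\lambda(F_t(g),z)$, where $F_t(y)=\sum\langle t^2,yt^3\rangle t^1$.

By the Peter--Weyl theorem, the $F_t$ with values in $(V_Q)_n$ span a dense
subspace of the continuous conjugation-equivariant maps $\tilde G\to(V_Q)_n$.
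Any vector of $(V_Q)^C_n$ is the value at $g$ of such a map: define the map on the
conjugacy class, extend it continuously, and average. Since $(V_Q)_n$ is finite
dimensional, the $F_t(g)$ span $V_Q^C$. \qed

\medskip
The proof shows that $V_Q=\bigoplus R_\lambda\otimes\LL(\lambda)$, summed over
dominant $\lambda\in Q$, where $R_\lambda$ has highest weight $\lambda$. For
$0<q<1$ the denominator formula gives
\begin{equation}\label{lower}
\sum_{w\in W_\lambda}\det(w)q^{|\lambda+\rho_\lambda-w\rho_\lambda|^2/2}
=q^{|\lambda|^2/2}\prod_{\alpha\in\Phi_\lambda^+}
(1-q^{(\lambda+\rho_\lambda,\alpha)})\geq q^{|\lambda|^2/2}(1-q)^{|\Sigma|}.
\end{equation}

From now on $V$ is unitary and strongly rational, with $\W$ as a unitary
subalgebra. By Theorem \ref{nets}(1) and Lemma \ref{real}, its irreducible modules
decompose as $M^i=\bigoplus_{\lambda\in\h/W}m_i(\lambda)\LL(\lambda)$. Define
\begin{equation}\label{mu}
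\mu_i=\sum_{\lambda\in\h/W}m_i(\lambda)\sum_{y\in W}\ \sum_{w\in W_\lambda}
\det(w)\,\delta_{y(\lambda+\rho_\lambda-w\rho_\lambda)}.
\end{equation}
Weight spaces are finite dimensional and
$|\lambda+\rho_\lambda-w\rho_\lambda|\geq|\lambda|$. So $\mu_i$ is a $W$-invariant
measure on $\h$ with integer masses and locally finite support. The function
$e^{\pi i|\xi|^2}$ is constant on its support. We write $\mu(\xi)$ for the mass of
an atomic measure at $\xi$, and take Fourier transforms with kernel
$e^{-2\pi i(\xi,\zeta)}$.

\begin{prop}\label{fourier}
The total variation of $\mu_i$ has polynomial growth, and
$\hat\mu_i=\sum_js_{ij}\mu_j$.
\end{prop}

\pf By (\ref{zhu}) and the nonnegativity of the weights,
$\eta(\sqrt{-1}\,t)^\ell Z_{M^i}(\vac,\sqrt{-1}\,t)=O(t^{-\ell/2})$ as $t\to0$.
With (\ref{lower}) this gives
$\sum m_i(\lambda)e^{-\pi t|\lambda|^2}=O(t^{-\ell/2-|\Sigma|})$, which proves the
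first assertion. By Lemma \ref{trace},
$$|W|\,Z_{M^i}(v,\tau)=\int Z_\xi(v,\tau)\,d\mu_i(\xi),\qquad v\in\W.$$
For $v\in M(1)_{[k]}$ we have the transformation law
$$Z_\xi(v,-1/\tau)=\tau^k\int_\h e^{-2\pi i(\xi,\zeta)}Z_\zeta(v,\tau)\,d\zeta,$$
which is the limit of (\ref{zhu}) for $V_{nQ}$ as $n\to\infty$. Comparing with
(\ref{zhu}) for $V$, we see that the $W$-invariant tempered distribution
$\hat\mu_i-\sum s_{ij}\mu_j$ annihilates $\xi\mapsto Z_\xi(v,\sqrt{-1})$ for
every $v\in\W$.

This function is $e^{-\pi|\xi|^2}$ times an invariant polynomial. If $v$ is
homogeneous with nonzero symbol, the leading term of the polynomial is a nonzero
multiple of that symbol. By Theorem \ref{casimir} all invariant polynomials
occur. Their products with $e^{-\pi|\xi|^2}$ are dense in the space of invariant
Schwartz functions, so the distribution is zero. \qed

\section{The degenerate part of $V$}

We show in this section that the modules $\LL(\lambda)\subset V$ with
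$\lambda\in Q$ span a subalgebra $V_Q^H$, and that $H^0$ is a torus. The first two
statements are essentially those of \cite[Section 3]{C}.

Let $\N\subset\A$ be conformal nets and $\rho$ a DHR endomorphism of $\N$ localized
in an interval $I$. Call $b\in\A(I)$ \emph{charged} for $\rho$ if $nb=b\rho(n)$
for all $n\in\N(J)$, $J\supset I$. A nonzero charged operator restricts to a
nonzero intertwiner from $\rho$ to the vacuum space $\mathcal H_\A$.

\begin{lem}\label{charged}
If $\rho$ is irreducible of finite dimension $d_\rho$, then every intertwiner
$w$ from $\rho$ to $\mathcal H_\A$ is the restriction of a charged operator.
\end{lem}

\pf We may take $w$ isometric. For $a\in\A(I')$ the operator $w^*aw$ lies in
$\rho(\N(I))'$. Let $E$ be the conditional expectation of this algebra onto
$\N(I')$, so that $E\geq d_\rho^{-2}\,{\rm id}$. Then $a\mapsto E(w^*aw)$ is a
normal conditional expectation of $\A(I')$ onto $\N(I')$. By irreducibility of the
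inclusion it is the one preserving the vacuum state. Hence
$\|aw\vac\|\leq d_\rho\|a\vac\|$. So $ba\vac=aw\vac$ defines an element
$b\in\A(I')'=\A(I)$, and $b$ restricts to $w$. Finally $nb\vac=b\rho(n)\vac$, and
$\vac$ is separating for $\A(J)$. \qed

\begin{prop}\label{compact}
Let $K$ be a compact group of automorphisms of a conformal net $\mathcal F$, and
let $\N=\mathcal F^K\subset\A$. The irreducible subrepresentations of
$\mathcal H_\A$ which occur in $\mathcal H_{\mathcal F}$ span the vacuum space of
a subnet of $\A$. This subnet is isomorphic over $\N$ to $\mathcal F^H$ for a
closed subgroup $H\subset K$.
\end{prop}

\pf These sectors generate a tensor category equivalent to ${\rm Rep}\,K$.
Products of charged operators are charged. By Frobenius reciprocity, the adjoint
of a charged operator for $\rho$ is a charged operator for $\bar\rho$ times an
element of $\N(I)$. So the spaces $b\,\N(I)$, with $b$ charged for an object of
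this category localized in $I$, span a $*$-algebra. The weak closures form a
covariant subnet, which has the stated vacuum space by Lemma \ref{charged}. It is
a local extension of $\mathcal F^K$ containing only sectors from
$\mathcal H_{\mathcal F}$. By \cite[Section 3]{C} every such extension is an
$\mathcal F^H$. \qed

\medskip
By Theorem \ref{nets}(2), the sum of the submodules $\LL(\lambda)\subset V$ with
$\lambda\in Q$ is therefore a subalgebra $V_Q^H$ with $H\subset G$ closed. After
conjugation, a maximal torus $T_H$ of $H^0$ lies in $T$. Let $\sigma$ be the
$W$-invariant probability measure on $T$ whose image in the space $T/W$ of
conjugacy classes equals the image of the Haar measure of $H$.

\begin{lem}\label{haar}
For $\beta\in Q$ we have $\mu_0(\beta)=|W|\int_Tx^\beta d\sigma$.
\end{lem}

\pf Write $\sum_{y\in W}x^{y\beta}=\sum a_\lambda\,{\rm ch}\,R_\lambda$. By Weyl's
formula, $a_\lambda$ is the sum of $\det(w)$ over the pairs $(y,w)$ with
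$y\beta=\lambda+\rho_\lambda-w\rho_\lambda$. Since $m_0(\lambda)=\dim R_\lambda^H$
for $\lambda\in Q$, both sides equal $\sum a_\lambda\dim R_\lambda^H$. \qed

\medskip
Let $Z\subset T_\C$ be the Zariski closure of the image of $\bigcup_i\supp\mu_i$.
For $\beta\in Q$, let $X_\beta$ be multiplication by $x^\beta$ and $U_\beta$
translation by $\beta$. These operators commute, so the coordinate ring of
$T_\C\times T_\C$ acts on tempered distributions. Let $\mathcal Z$ be the zero set
of the annihilator of $\mu_0,\dots,\mu_d$. A \emph{torsion coset} is a translate
of a subtorus by an element of finite order.

\begin{lem}\label{components}
Each irreducible component of $\mathcal Z$ is a torsion coset of $P\times P$ for
some subtorus $P\subset T_\C$. The first projection of $\mathcal Z$ is $Z$.
\end{lem}

\pf The span of the $\mu_i$ is stable under the Fourier transform and under
multiplication by $e^{\pi i|\xi|^2}$. As $Q$ is even, conjugation by the latter
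fixes $X_\beta$ and sends $U_\beta$ to $X_\beta U_\beta$. Hence $\mathcal Z$ is
invariant under $SL_2(\Z)$. A component $\mathcal Y$ is then invariant under
$(g,h)\mapsto(g,g^nh)$ and $(g,h)\mapsto(gh^n,h)$ for some $n>0$.

The characters which are constant roots of unity on the first projection of
$\mathcal Y$ form a saturated subgroup of $Q$. Let $P_1$ be the subtorus on which
they are trivial, and define $P_2$ similarly from the second projection. For
$(g,h)$ outside countably many proper subvarieties of $\mathcal Y$, no other
character takes a root of unity as its value at $g$. The Zariski closure of
$\langle g^n\rangle$ then contains $P_1$, so $\{g\}\times hP_1\subset\mathcal Y$.
By density $\mathcal Y$ is invariant under $1\times P_1$, and so
$P_1\subset P_2$. Symmetrically it is invariant under $P_2\times1$, and
$P_2\subset P_1$. This proves the first assertion.

In particular the first projection of $\mathcal Z$ is closed. A function $f$
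vanishes on it if and only if a power of $f$ annihilates every $\mu_i$. Since the
$\mu_i$ are atomic, this means that $f$ vanishes on $Z$. \qed

\medskip
Fix an irreducible component $Z_0$ of $Z$. It is a torsion coset. Let $\Phi$ be the
set of roots $\alpha$ with $x^\alpha=1$ on $Z_0$. Put $Q_\Phi=\Z\Phi$, of rank $r$,
and $\Phi^*=\{\xi\in\h\mid(\xi,\Phi)\subset\Z\}$. Call a Laurent polynomial $f$ a
\emph{cutoff} for $Z_0$ if
\begin{itemize}
\item[(a)] $f\geq0$ on $T$, and $f$ is not identically zero on $Z_0$;
\item[(b)] $f$ vanishes on $\{x^\alpha=1\}$ for every root $\alpha\notin\Phi$;
\item[(c)] $f$ vanishes on the first projection of every component of
$\mathcal Z$ whose first projection is not $Z_0$.
\end{itemize}
None of the sets in (b) and (c) contains $Z_0$. So some $f_0$ with algebraic
coefficients vanishes on all of them but not on $Z_0$, and the Laurent polynomial
equal to $|f_0|^2$ on $T$ is a cutoff. If $Z_0$ is a subtorus, it is defined over
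$\Q$. We may then replace $f_0$ by a multiple of the product of its Galois
conjugates, and obtain a cutoff with integer coefficients.

\begin{lem}\label{positive}
Let $f$ be a cutoff. There is $n>0$ such that each $f\mu_i$ is invariant under
translation by $nQ_\Phi$. The measures
$$\kappa_i=\sum_{\beta\in Q_\Phi/nQ_\Phi}U_\beta(f\mu_i)$$
are nonnegative and not all zero, and $\kappa_i(\xi)\in\Z f(\xi)$ for all $\xi$.
\end{lem}

\pf Consider a component of $\mathcal Z$ projecting onto $Z_0$. It is a torsion
coset of $P\times P$, and the characters in $Q_\Phi$ are trivial on $P$. So for a
suitable $n$, the element $f(X)(1-U_{n\beta})$ vanishes on all of $\mathcal Z$ for
every $\beta\in Q_\Phi$. Some power of it annihilates $\mu_i$. The exponent of
$f(X)$ can be reduced to one because the measures involved are atomic. The same
holds for $1-U_{n\beta}$ because the Fourier transform of $f\mu_i$ is atomic. This
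gives the periodicity. The last assertion holds because $f$ is $Q$-periodic.

Suppose $f(\xi)\mu_i(\xi)\neq0$. Such $i$ and $\xi$ exist by (a) and the definition
of $Z$. By (b) and (c), $\Phi_\xi=\Phi$. Each innermost sum in (\ref{mu}) is
supported either inside $\xi+Q_\Phi$ or outside it. Hence (\ref{lower}) gives,
for small $t>0$,
$$\sum_{\zeta\in\xi+Q_\Phi}\mu_i(\zeta)e^{-\pi t|\zeta|^2}\geq a\,t^{|\Sigma|}$$
with $a>0$. Let $k$ be the sum of $\mu_i$ over one period in $\xi+Q_\Phi$, and
$\xi'$ the component of $\xi$ orthogonal to $\Phi$. By Poisson summation the left
side is $e^{-\pi t|\xi'|^2}t^{-r/2}(a'k+O(e^{-b/t}))$ with $a',b>0$. Therefore
$k>0$. On this coset $\kappa_i=kf(\xi)$. \qed

\medskip
Define atomic measures with locally finite support by
$$\nu_i(\xi)=n^r\,1_{\Phi^*}(\xi)\sum_{\beta}f_\beta\,\mu_i(\xi+\beta).$$
By Proposition \ref{fourier}, the measure $\sum f_\beta\mu_i(\cdot+\beta)$ has
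Fourier transform $\sum_js_{ij}f\mu_j$, which is $nQ_\Phi$-periodic. Summing its
translates over a period and using orthogonality of characters, we get
\begin{equation}\label{nuhat}
\hat\nu_i=\sum_js_{ij}\kappa_j.
\end{equation}
Testing $\nu_i$ against Gaussians concentrating at $\xi$ gives
\begin{equation}\label{mean}
\nu_i(\xi)=\lim_{t\to0}\ t^{\ell/2}\int e^{2\pi i(\xi,\zeta)}
e^{-\pi t|\zeta|^2}\,d\hat\nu_i(\zeta).
\end{equation}
Finally, Lemma \ref{haar} gives
\begin{equation}\label{nuQ}
\nu_0(\gamma)=n^r|W|\int_Tx^\gamma f\,d\sigma,\qquad\gamma\in Q.
\end{equation}

\begin{lem}\label{TH}
The complexification of $T_H$ is an irreducible component of $Z$.
\end{lem}

\pf Suppose $p$ vanishes on $Z$. Then $p\hat\mu_0=0$, so
$\sum p_\beta\mu_0(\gamma+\beta)=0$ for all $\gamma\in Q$, and $p\sigma=0$ by Lemma
\ref{haar}. Hence $T_H\subset\supp\sigma\subset Z$.

Now let $Z_0$ be any component and $f$ a cutoff for it. Since all $s_{0j}>0$, the
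measure $\hat\nu_0$ is nonnegative and nonzero. By (\ref{mean}),
$|\nu_0(\xi)|\leq\nu_0(0)$, so $\nu_0(0)>0$ and $\int f\,d\sigma>0$. If $p$ is not
identically zero on $Z_0$, then $|p|^2f$ is again a cutoff, so $p$ does not vanish
on $\supp\sigma$. Thus $Z_0$ lies in the Zariski closure of $\supp\sigma$.

With $m=[H:H^0]$, every $g\in\supp\sigma$ satisfies
$g^m\in\bigcup_{y\in W}yT_H$. So $\dim_\C Z_0\leq\dim T_H$ for every component
$Z_0$, and the lemma follows. \qed

\medskip
For the rest of this section $Z_0$ is the complexification of $T_H$, and $f$ is a
cutoff with integer coefficients. For $\Lambda\subset\h$ let $\delta_\Lambda$ be
the counting measure.

\begin{lem}\label{combs}
Each $\kappa_j$ is $f$ times a finite linear combination of measures
$\delta_\Lambda$, where the $\Lambda$ are cosets of lattices of rank $\ell$.
\end{lem}

\pf By (\ref{mean}) for $i=0$ and $\xi=0$, the measures
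$t^{\ell/2}e^{-\pi t|\zeta|^2}\kappa_j$ have bounded mass as $t\to0$. Take weak
limit points on the Bohr compactification of $\h$. By (\ref{mean}), the
integer-valued function $\nu_i$ on the discrete group $\h$ is the Fourier
transform of a finite measure. Theorem \ref{cohen} writes it as a finite sum of
nonzero functions $\phi_s$, each a finite combination of characteristic functions
of cosets of a subgroup $B_s$. Merging terms, we may assume the $B_s$ pairwise
incommensurable.

We claim that all $B_s$ are discrete in the usual topology. Otherwise choose a
nondiscrete $B_s$ which is maximal for inclusion up to finite index. Then every
other $B_{s'}$ meets it in a subgroup of infinite index. Let $\Lambda$ be a coset
of $B_s$ on which $\phi_s\neq0$. Outside finitely many, say $k$, cosets of
subgroups of infinite index, $\Lambda$ lies in $\supp\nu_i$. A group is not a
finite union of cosets of subgroups of infinite index, so there are
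$a_0,\dots,a_k\in B_s$ whose differences lie in none of these subgroups. For
$\xi\in\Lambda$, each exceptional coset contains at most one of the points
$\xi+a_j$. Hence $\Lambda\subset\bigcup_j(\supp\nu_i-a_j)$. This set is locally
finite, a contradiction.

Now apply Poisson summation. Discrete subgroups of rank less than $\ell$ contribute
no atoms to $\hat\nu_i$, and $\hat\nu_i$ is atomic. Inverting $(s_{ij})$ in
(\ref{nuhat}) we obtain a finite sum
$$\kappa_j=\sum_\Lambda p_\Lambda\delta_\Lambda,$$
where the $\Lambda$ are cosets of lattices of rank $\ell$ and the $p_\Lambda$ are
trigonometric polynomials on $\h$ with arbitrary real frequencies. Passing to
sublattices, we may assume that two different $\Lambda$ meet inside a hyperplane.
The frequencies of $f$ and $p_\Lambda$ map $\Lambda$ to a compact torus. We may also
assume that the closure $K_\Lambda$ of the image is a connected coset.

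Off finitely many hyperplanes we have $p_\Lambda\in\Z f$ on $\Lambda$, by Lemma
\ref{positive}. These points are dense in $K_\Lambda$ by equidistribution. So
$p_\Lambda/f$ is locally constant wherever $f\neq0$ on $K_\Lambda$, and
$p_\Lambda$ vanishes identically on $K_\Lambda$ if $f$ does. By analyticity,
$p_\Lambda$ is a constant multiple of $f$ on $K_\Lambda$. \qed

\begin{theorem}\label{torus}
$H^0$ is a torus.
\end{theorem}

\pf Substitute Lemma \ref{combs} in (\ref{nuhat}) and (\ref{mean}). The image of each
$\Lambda$ in $T$ is equidistributed in a coset of a closed subgroup. Comparing
Fourier coefficients with (\ref{nuQ}), we find a finite sum
$$f\sigma=f\sum_sb_s\sigma_s,$$
where the $\sigma_s$ are the invariant measures on distinct cosets of subtori of
$T$. Except for the Haar measure $dg$ of $T_H$ itself, all of these are singular
with respect to $dg$. Moreover $f\neq0$ almost everywhere on $T_H$. Hence the part
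of $\sigma$ which is absolutely continuous with respect to $dg$ has constant
density.

The compact set $H\setminus H^0$ contributes nothing to $\sigma$ near $1$. By
Weyl's integration formula, the density near $1$ is a positive multiple of
$$\sum_{y\in W,\ yT_H=T_H}\ \prod_{\alpha>0}|1-\alpha(yg)|^2,$$
where $\alpha$ runs over the positive roots of $H^0$. If $H^0$ has a root, this
function vanishes at $1$ and is positive almost everywhere. It is then not
constant near $1$. So $H^0$ has no roots. \qed

\section{Classification}

Theorem \ref{torus} shows that $V$ contains a finite orbifold of an algebra
containing $M(1)$. We first undo this orbifold.

\begin{prop}\label{finite}
Let a finite group $\Gamma$ act faithfully on a conformal net $\mathcal B$, and let
$\N=\mathcal B^\Gamma\subset\A$ with $\A$ completely rational. Suppose no
nontrivial sector of $\N$ occurs in both $\mathcal H_{\mathcal B}$ and
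$\mathcal H_\A$. Then the action of $\Gamma$ extends to a completely rational net
$\mathcal U\supset\mathcal B$ such that $\mathcal U^\Gamma$ is isomorphic over
$\N$ to a subnet of $\A$.
\end{prop}

\pf Remove a point of the circle. The sectors in $\mathcal H_{\mathcal B}$ generate a
category $\mathcal T\simeq{\rm Rep}\,\Gamma$. We use $\alpha$-induction \cite{LR}.
For $\rho\in\mathcal T$ and $a\in\A(I)$, put $\alpha^\pm_\rho(a)=u^*au$. Here $u$
is a local unitary of $\N$ intertwining $\rho$ with an endomorphism localized to
the right, respectively to the left, of $I$. By locality this does not depend on
$u$. The $\alpha^\pm$ are tensor functors, $\alpha_\rho^\pm$ extends $\rho$, and it
preserves $\A(I)$ if $\rho$ is localized in $I$.

Let $r:{\rm id}\to\bar\rho\rho$ and $\bar r:{\rm id}\to\rho\bar\rho$ be standard
isometries, and put
$$E_\rho(a)=r^*\alpha^-_{\bar\rho}\alpha^+_\rho(a)r.$$
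This map depends only on the class of $\rho$. It is thus a normal unital completely
positive map of each $\A(I)$, and $d_\rho E_\rho$ is additive in $\rho$. It is a
bimodule map over the local operators of $\N$, so it commutes with every
$\alpha^\pm_{\rho'}$. Taking $\bar\rho'(r)r'$ as the isometry for $\rho\rho'$, we
get $E_{\rho\rho'}=E_{\rho'}E_\rho$. Consequently the sum over irreducible sectors
$$E=|\Gamma|^{-1}\sum_\rho d_\rho^2E_\rho$$
satisfies $E_\rho E=E$, $E^2=E$ and $E\geq|\Gamma|^{-1}{\rm id}$. So $E$ is a
faithful conditional expectation onto a subalgebra $\A_0(I)\supset\N(I)$ of index
at most $|\Gamma|$.

If $a\in\A_0(I)$, then $E_\rho$ fixes $a$ and $a^*a$. This forces
$\alpha^-_{\bar\rho}\alpha^+_\rho(a)r=ra$. Apply $\alpha^-_\rho$ and multiply on
the left by $\bar r^*$. Since $\bar r^*\rho(r)$ is a nonzero scalar, we get
$\alpha^+_\rho(a)=\alpha^-_\rho(a)$. Conversely these equalities imply $E(a)=a$.
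Thus $\A_0(I)$ consists of the elements of $\A(I)$ commuting with all intertwiners
between objects of $\mathcal T$ localized on opposite sides of $I$ within a larger
interval. This description shows that $\A_0$ is a covariant subnet. It is
completely rational by Theorem \ref{nets}(3).

On $\A_0$ the endomorphisms $\alpha_\rho=\alpha^\pm_\rho$ are localized, and are
transported by the same unitaries as $\rho$. So $\alpha$ is a braided functor from
$\mathcal T$ to the DHR category of $\A_0$. An intertwiner from $\alpha_\rho$ to
the identity is a charged operator for $\rho$. By hypothesis it vanishes if $\rho$
is irreducible and nontrivial. Hence $\alpha$ sends the commutative Q-system of
$\N\subset\mathcal B$ to a connected commutative Q-system. By \cite{LR} this
defines a local extension $\mathcal U\supset\A_0$ of finite index, in which $\N$
and the new generator generate $\mathcal B$. The group $\Gamma$ acts through its
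action on the Q-system, and $\mathcal U^\Gamma=\A_0$. \qed

\medskip
The next fact is well known; see \cite{BMT} for rank one.

\begin{lem}\label{lattice}
A completely rational net $\mathcal U\supset\A_{M(1)}$ is isomorphic over
$\A_{M(1)}$ to $\A_{V_L}$ for an even lattice $L\subset\h$ of rank $\ell$.
\end{lem}

\pf By positivity of the energy, $\mathcal H_{\mathcal U}$ is the tensor product of
the Fock space with a space on which the zero modes act \cite{BMT}. The unitaries
$e^{ia(0)}$, $a\in\h$, fix the vacuum, and by locality they are automorphisms of
$\mathcal U$. The automorphism group of a split net is compact \cite{DoL}. Hence
$\mathcal H_{\mathcal U}$ is a direct sum of completed modules $M(1,\lambda)$.

Let $L$ be the set of $\lambda$ which occur. These sectors are automorphisms, so by
Lemma \ref{charged} and irreducibility they have unitary charged operators. Thus
$L$ is a group. It is an even lattice because $L(0)$ has integral spectrum. Now
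apply Proposition \ref{compact} to $\mathcal F=\A_{V_L}$ and the dual group of $L$.
All charges occur, so $\mathcal U\cong\A_{V_L}$. If $L$ had rank less than $\ell$,
this net would have infinitely many sectors. \qed

\begin{definition}
A pair $(L,\Gamma)$ is \emph{of type $Q$} if it arises as follows. There are a
closed subgroup $H\subset G$ and a closed normal subgroup $S\subset H$ of finite
index with $S\subset T$ and $\Gamma=H/S$. The lattice $L\subset\h$ is even of rank
$\ell$ and contains $Q_S$. The group $\Gamma$ acts on $V_L$ by unitary
automorphisms extending its action on $V_{Q_S}=V_Q^S$.
\end{definition}

Here is the main result of the paper.

\begin{theorem}\label{classification}
Let $V$ be a unitary strongly rational vertex operator algebra having $\W$ as a
unitary conformal subalgebra. Then there are a pair $(L,\Gamma)$ of type $Q$ and a
normal subgroup $N$ of $\Gamma$ such that $V$ is an extension of $V_L^\Gamma$ of the
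form (\ref{main}). Each $M(g)$ is an irreducible $g$-twisted $V_L$-module which is
invertible under fusion, and $M(1_\Gamma)=V_L$. One may take $S=H^0$.
Alternatively one may take $|\Gamma|\leq J(\ell)$, where $J(\ell)$ depends only on
$\ell$.

Conversely, for $(L,\Gamma)$ of type $Q$, every simple extension of $V_L^\Gamma$ of
CFT type is unitary and strongly rational, and has $\W$ as a unitary subalgebra.
\end{theorem}

\pf Let $H$ be as in Section 4. By Theorem \ref{torus}, $S=H^0$ is one possible
choice of $S$.

For the other choice we use Jordan's theorem in the following form. There is an open
conjugation-invariant neighbourhood $O$ of $1$ in $G$ such that, in any finite
subgroup, the elements lying in $O$ have commuting logarithms. Since $H^0$ is a
torus, $H$ contains a dense increasing union of finite subgroups. So the same holds
for $H$. The closed subgroup $S$ generated by $H\cap O$ is normal in $H$ and, after
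conjugation, lies in $T$. Choose a neighbourhood $O_1$ of $1$ with
$O_1O_1^{-1}\subset O$. Its translates by representatives of $H/S$ are disjoint, so
$[H:S]\leq{\rm vol}(G)/{\rm vol}(O_1)$. There are finitely many $Q$ of rank $\ell$,
and this gives $J(\ell)$.

With either choice, take $\mathcal B=\A_{V_Q^S}$ and $\Gamma=H/S$. A sector of
$\A_{V_Q^H}$ occurring in $\mathcal H_{\mathcal B}$ is a sum of completed modules
$\LL(\lambda)$ with $\lambda\in Q$. In $V$ all such modules lie in $V_Q^H$. Hence
Proposition \ref{finite} applies to $\A=\A_V$. By Lemma \ref{lattice} and Theorem
\ref{nets}(2) we obtain a pair $(L,\Gamma)$ of type $Q$ with
$V_Q^H\subset V_L^\Gamma\subset V$. Choose $L$ maximal with this property.

By Theorem \ref{orb} and \cite{HKL}, $V$ is a commutative algebra with a
nondegenerate invariant pairing in the category of $V_L^\Gamma$-modules. Moreover
$V=\tilde V^\Gamma$, where the induced algebra $\tilde V=\bigoplus_{g\in\Gamma}M(g)$
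is graded by the twisting. Its component of degree $1_\Gamma$ is a commutative
algebra of $V_L$-modules with a nondegenerate pairing. This component is connected,
because
$${\rm Hom}_{V_L}(V_L,\tilde V)\cong{\rm Hom}_{V_L^\Gamma}(V_L,V)=\C.$$
Indeed, each nontrivial isotypic component of $V_L$ under $\Gamma$ is generated over
$V_L^\Gamma$ by the corresponding component of $V_Q^S$ \cite{DLM}, and the latter has
no nonzero $V_Q^H$-map to $V$. So $M(1_\Gamma)=V_{L'}$ for an even lattice
$L'\supset L$, and $V_{L'}^\Gamma\subset V$. For $g\in\Gamma$ the automorphism $g^*g$
of $V_{L'}$ is positive and lies in the finite group fixing $V_L$, so $g$ is unitary.
Maximality gives $L'=L$.

Suppose $X=M(g)\neq0$ and put $X'=M(g^{-1})$. The multiplication maps
$e:X\boxtimes X'\to V_L$ and $e':X'\boxtimes X\to V_L$ are now nondegenerate
pairings. Associativity reads $e\boxtimes1_X=1_X\boxtimes e'$. If
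$\iota:V_L\to X\boxtimes X'$ is the coevaluation for $e'$, this gives
$\iota e=1_{X\boxtimes X'}$. So $X$ is invertible, and in particular irreducible. By
associativity and equivariance, $N=\{g\mid M(g)\neq0\}$ is a normal subgroup.

For the converse, $\W\subset V_Q^H\subset V_L^\Gamma$, and $V_L^\Gamma$ is unitary and
strongly rational. Its module category is unitary \cite{O}. Its simple extensions of
CFT type are therefore strongly rational \cite{HKL} and are unitary extensions
\cite{CGGH}. \qed

\medskip
Since $V$ is $\Z$-graded, each $M(g)$ in (\ref{main}) contains a nonzero vector of
integral weight. At small central charge this often forces $N=1$. We first recover
the known list.

\begin{cor}
A unitary strongly rational vertex operator algebra with $c=1$ is $V_L$ or $V_L^+$
with $L$ of rank one, or $V_{A_1}^\Gamma$ with $\Gamma=A_4,S_4,A_5$.
\end{cor}

\pf Take $Q=A_1$ and $S=H^0$. If $H=SO(2)$, then $V=V_L$. If $H=O(2)$, then $\Gamma$
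is generated by a lift of $-1$, whose twisted modules have weights in
$\frac1{16}+\frac12\Z$. So $N=1$ and $V=V_L^+$. If $H$ is finite, then $L=Q$. The
modules twisted by $g\neq1$ have weights in $t^2+\Z$ with $t\in\Q$ and $2t\notin\Z$,
so $N=1$ and $V=V_{A_1}^H$. Cyclic and dihedral $H$ give members of the first two
series. \qed

\medskip
Let $F$ be the free fermion superalgebra, with $c=1/2$. For a positive definite
integral lattice $K$ of rank one, let $(V_K\otimes F)^+$ be the fixed points of the
product of a lift of $-1$ on $V_K$ and the parity automorphism of $F$.

\begin{cor}\label{super}
Let $B$ be a unitary $N=1$ vertex operator superalgebra with $c=3/2$ whose even part
is strongly rational. As a vertex operator superalgebra, $B$ is isomorphic to one of
$$V_K\otimes F,\qquad(V_K\otimes F)^+,\qquad
(F^{\otimes3})^\Gamma\quad(\Gamma=A_4,S_4,A_5).$$
\end{cor}

\pf The unitary Neveu--Schwarz algebra with $c=3/2$ is $(F^{\otimes3})^{SO(3)}$; see
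\cite{Mi}. We have $(F^{\otimes4})_{\bar0}=V_Q$ for
$Q=\{(a,b)\in\Z^2\mid a+b\in2\Z\}\cong A_1\oplus A_1$. The rotations of the first
three fermions form the diagonal subgroup $D$ of $G=SO(3)\times SO(3)$.

Put $V=(B\otimes F)_{\bar0}$. It is unitary, it is strongly rational as a simple
extension of $B_{\bar0}\otimes L(\frac12,0)$, and it contains $V_Q^D$. Let $e$ be the
Virasoro element of the last fermion. Its module $L(\frac12,\frac1{16})$ does not
occur in $V$, and $B$ is recovered from the multiplicity spaces of $L(\frac12,0)$ and
$L(\frac12,\frac12)$.

The copy of $V_Q^D$ in $V$ lies in $V_Q^H$. By Theorem \ref{nets}(2) it equals
$V_Q^{D'}$, where $D'\supset H$ and $\dim R^{D'}=\dim R^D$ for all $G$-modules $R$.
Thus $D'$ is a proper subgroup projecting onto both factors, so it is conjugate to
$D$. We may assume $H\subset D'=D$. This preserves $e$, since a direct calculation in
the three-dimensional space $(V_Q^D)_2$ shows that $e$ is its only Virasoro element of
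central charge $1/2$. Apply Theorem \ref{classification} with $S=H^0$.

Suppose $H$ is finite, so that $L=Q$. Let $g\neq1$ be a rotation through $2\pi t$,
with $t\in\Q\setminus\Z$. In an irreducible $g$-twisted $V_Q$-module, either $e$ acts
only through $L(\frac12,\frac1{16})$, or all weights lie in
$\frac12(t+\Z)^2+\frac12\Z$. Neither case can contribute to $V$. So $V=V_Q^H$ and
$B=(F^{\otimes3})^H$. Cyclic and dihedral $H$ give members of the first two series.

Otherwise $S=SO(2)$ and $Q_S=0\oplus2\Z$. The Miyamoto involution of $e$ on $V_L$ is
trivial on $V_L^\Gamma$, so it belongs to $\Gamma$. It is trivial on $V_Q^S$, so it is
the identity. Hence the second coordinates of $L$ are integers, and
$V_L=(V_K\otimes F\otimes F)_{\bar0}$, where $K$ is the first projection of $L$. If
$H=SO(2)$, then $B=V_K\otimes F$. If $H=O(2)$, the generator of $\Gamma$ fixes $e$ and
acts as $-1$ on $\h$. Its twisted modules have weights in $\frac18+\frac12\Z$. So
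$N=1$ and $B=(V_K\otimes F)^+$. \qed

\begin{thebibliography}{CKLW}
\bibitem[A]{A} T. Arakawa, Representation theory of $W$-algebras, Invent. Math. 169
(2007).
\bibitem[BMT]{BMT} D. Buchholz, G. Mack and I. Todorov, The current algebra on the
circle as a germ of local field theories, Nucl. Phys. B Proc. Suppl. 5B (1988).
\bibitem[C]{C} S. Carpi, On the representation theory of Virasoro nets, Comm. Math.
Phys. 244 (2004).
\bibitem[CGG]{CGG} S. Carpi, T. Gaudio and L. Giorgetti, Algebra objects in direct
limit completions of compact Lie group duals and the classification of $c=1$ vertex
operator algebras, arXiv:2609.00347.
\bibitem[CGGH]{CGGH} S. Carpi, T. Gaudio, L. Giorgetti and R. Hillier, Haploid
algebras in $C^*$-tensor categories and the Schellekens list, Comm. Math. Phys. 402
(2023).
\bibitem[CKLW]{CKLW} S. Carpi, Y. Kawahigashi, R. Longo and M. Weiner, From vertex
operator algebras to conformal nets and back, Mem. Amer. Math. Soc. 254 (2018).
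\bibitem[Co]{Co} P. Cohen, On a conjecture of Littlewood and idempotent measures,
Amer. J. Math. 82 (1960).
\bibitem[Cor]{Cor} A. C\'ordoba, Dirac combs, Lett. Math. Phys. 17 (1989).
\bibitem[DGH]{DGH} L. Dixon, P. Ginsparg and J. Harvey, $\hat c=1$ superconformal
field theory, Nucl. Phys. B306 (1988).
\bibitem[DJ]{DJ} C. Dong and C. Jiang, Representations of the vertex operator algebra
$V_{L_2}^{A_4}$, J. Algebra 377 (2013).
\bibitem[DJX]{DJX} C. Dong, X. Jiao and F. Xu, Quantum dimensions and quantum Galois
theory, Trans. Amer. Math. Soc. 365 (2013).
\bibitem[DL]{DL} C. Dong and J. Lepowsky, Generalized Vertex Algebras and Relative
Vertex Operators, Birkh\"auser, 1993.
\bibitem[DLM]{DLM} C. Dong, H. Li and G. Mason, Compact automorphism groups of vertex
operator algebras, Int. Math. Res. Not. (1996).
\bibitem[DM]{DM} C. Dong and G. Mason, Rational vertex operator algebras and the
effective central charge, Int. Math. Res. Not. (2004).
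\bibitem[DoL]{DoL} S. Doplicher and R. Longo, Standard and split inclusions of von
Neumann algebras, Invent. Math. 75 (1984).
\bibitem[FKRW]{FKRW} E. Frenkel, V. Kac, A. Radul and W. Wang, $W_{1+\infty}$ and
$W(gl_N)$ with central charge $N$, Comm. Math. Phys. 170 (1995).
\bibitem[GR]{GR} T. Gannon and B. Rayhaun, Classification of rational $c=1$ vertex
operator algebras and vertex operator superalgebras, arXiv:2609.00122.
\bibitem[G]{G} P. Ginsparg, Curiosities at $c=1$, Nucl. Phys. B295 (1988).
\bibitem[HKL]{HKL} Y.-Z. Huang, A. Kirillov and J. Lepowsky, Braided tensor categories
and extensions of vertex operator algebras, Comm. Math. Phys. 337 (2015).
\bibitem[KR]{KR} V. Kac and A. Radul, Representation theory of the vertex algebra
$W_{1+\infty}$, Transform. Groups 1 (1996).
\bibitem[K]{K} E. Kiritsis, Proof of the completeness of the classification of
rational conformal theories with $c=1$, Phys. Lett. B217 (1989).
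\bibitem[Ko]{Ko} M. Kolountzakis, On the structure of multiple translational tilings
by polygonal regions, Discrete Comput. Geom. 23 (2000).
\bibitem[Li]{Li} H. Li, The physics superselection principle in vertex operator
algebra theory, J. Algebra 196 (1997).
\bibitem[Lo]{Lo} R. Longo, Conformal subnets and intermediate subfactors, Comm. Math.
Phys. 237 (2003).
\bibitem[LR]{LR} R. Longo and K.-H. Rehren, Nets of subfactors, Rev. Math. Phys. 7
(1995).
\bibitem[Mc]{Mc} R. McRae, Twisted modules and $G$-equivariantization in logarithmic
conformal field theory, Comm. Math. Phys. 383 (2021).
\bibitem[Me]{Me} Y. Meyer, Nombres de Pisot, nombres de Salem et analyse harmonique,
Lecture Notes in Math. 117, Springer, 1970.
\bibitem[Mi]{Mi} A. Milas, Fusion rings for degenerate minimal models, J. Algebra 254
(2002).
\bibitem[O]{O} OpenAI, Strongly rational unitary vertex operator algebras and
conformal nets, preprint, September 2026, github.com/openai/math.
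\bibitem[R]{R} A. Riesen, Associated varieties of finite-group orbifolds,
arXiv:2611.03611.
\bibitem[X]{X} F. Xu, Strong additivity and conformal nets, Pacific J. Math. 221
(2005).
\bibitem[Xu1]{Xu1} S. Xu, $C_2$-cofiniteness and rationality of the icosahedral
orbifold $V_{L_2}^{A_5}$, arXiv:2608.13872.
\bibitem[Xu2]{Xu2} S. Xu, Classification of strongly rational vertex operator algebras
with central and effective central charge one, arXiv:2609.29489.
\bibitem[Z]{Z} Y. Zhu, Modular invariance of characters of vertex operator algebras,
J. Amer. Math. Soc. 9 (1996).
\end{thebibliography}
\end{document}
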